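\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Inversion of Adjunction for Complete Intersections in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimal log discrepancies are among the basic invariants of singularities in birational geometry. Inversion of adjunction predicts that the minimal log discrepancy of a Cartier divisor can be computed on the ambient space. For local complete intersections this is known over algebraically closed fields, by means of jet schemes. We prove it in mixed characteristic, in every dimension and every residue characteristic, and give some applications. The proof builds a space of arcs for a possibly ramified regular local ring by integrating translations like those behind Gabber's theorem on normal bundles. It needs neither resolution of singularities nor the minimal model program, and it treats the ramified, unramified and characteristic $p$ cases together.
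\end{abstract}

\maketitle

\section{Introduction}

Let $(B,\m)$ be an excellent reduced local complete intersection of positive dimension. A \emph{divisor over $B$} is a discrete valuation ring $V$ whose fraction field is the residue field of a minimal prime of $B$, and for which $B\to V$ is local and essentially of finite type. Thus all our divisors are centered at $\m$. We write $v$ for the normalized valuation of $V$.

Both rings are Gorenstein and they agree generically, so a generator of $\omega_B$ is a rational section of $\omega_V$. Let $k_V$ be its order. For normal $B$ this is the usual discrepancy, and in general it is the discrepancy over the normalization, with the conductor as boundary \cite{Kol}.

Let $\fa=\prod_l\fa_l^{r_l}$ be a finite formal product of ideals, each containing a nonzerodivisor, with positive real exponents. Put $v(\fa)=\sum r_lv(\fa_l)$. The \emph{log discrepancy} and the \emph{minimal log discrepancy} are
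\[a(V;B,\fa)=1+k_V-v(\fa),\qquad \mld(B,\fa)=\inf_V a(V;B,\fa).\]
As usual, a negative infimum is replaced by $-\infty$. We omit $\fa$ when it is trivial.

It is natural to ask how this invariant changes on passing to a hypersurface. The expected answer is a conjecture of Shokurov and Koll\'ar \cite{Sho}, \cite[Chapter 17]{FA}, which in our setting takes the following form.

\begin{defn}
Let $h\in\m$ be a nonzerodivisor such that $B/h$ is reduced of positive dimension. We say that \emph{inversion of adjunction holds for $(B,h)$} if
\[\mld(B,(h)\cdot\fa)=\mld(B/h,\fa)\]
whenever every $\fa_l$ contains a nonzerodivisor on $B/h$.
\end{defn}

For complex varieties, Ein, Musta\c{t}\u{a} and Yasuda proved this when the ambient variety is smooth \cite{EMY}, and Ein and Musta\c{t}\u{a} extended it to local complete intersections \cite{EM}. Over algebraically closed fields of positive characteristic, Zhu treated log canonical thresholds \cite{Zhu}, and Ishii and Reguera treated minimal log discrepancies \cite{IR}.

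In mixed characteristic much less is known. Forms of inversion of adjunction hold in dimension two \cite{Kol}, and for threefolds of residue characteristic greater than $5$ \cite{MSTWW,BMPSTWW}. There is an analogue in all dimensions for perfectoid invariants \cite{MSTWW}, but these bound discrepancies only from one side. We know of no earlier proof in arbitrary dimension even for $B=\mathbb Z_p[[x_1,\dots,x_n]]$ and $h=p$.

Recall that a field $\kappa$ of characteristic $p$ is \emph{$F$-finite} if $[\kappa:\kappa^p]<\infty$. Our main result is as follows.

\begin{thm}\label{main}
Let $B$ be an excellent reduced local complete intersection whose residue field is $F$-finite of characteristic $p>0$. Let $h\in\m$ be a nonzerodivisor such that $B/h$ is reduced of positive dimension. Then inversion of adjunction holds for $(B,h)$.
\end{thm}

The hypothesis on the residue field holds at every point of characteristic $p$ on a scheme of finite type over $\mathbb Z$, or over a complete discrete valuation ring with perfect residue field.

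The proofs over a field use the space of arcs $\Spec k[[t]]\to X$. In mixed characteristic the usual substitute is the space of points with values in a fixed discrete valuation ring and its unramified extensions \cite{Gre,Seb}. It does not suffice here, because $p$ can vanish to any order along a divisor. Moreover, a ramified regular ring is not smooth over its coefficient ring, so its points with values in a fixed ring cannot be moved freely.

Our way around this has a parallel in Scheffelin's proof of the Second Vanishing Theorem for ramified regular local rings \cite{Sch}. That proof embeds a regular scheme in a projective space over the ring $A$ and uses a theorem of Gabber \cite[6.1.5]{Ber}: when $A$ is ramified, the normal bundle is globally generated along the closed fiber. The reason is that the regular parameters of $A$ can be translated to first order, exactly as over a field. Scheffelin suggests that ramification should be exploited in this way in other problems.

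We apply similar translations to regular curves in $\Spec A[[t]]$. For curves the translations generate the normal bundle everywhere, and they can be integrated to all orders, provided that the valuation ring of the curve is allowed to move too. The arcs of $A$ then form an affine space over the residue field. For $A=\mathbb Z_p$ this is the classical description of totally ramified extensions by the expansion of $p$ in a uniformizer, as in \cite{Del}.

The proof has several steps. In \S\ref{arcs} we construct arcs, define their codimension, and compute how it changes under a blowup. In \S\ref{divisors} we deduce that codimensions of arcs compute log discrepancies over a regular ring. In \S\ref{reduction} we reduce Theorem \ref{main} to one inequality. We prove that inequality in \S\ref{approx}, after using the normal bundle of an arc in \S\ref{smoothening} to resolve a complete intersection along the arc.

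The dictionary between arcs and divisors, and the strategy of imposing equations one coefficient at a time, are those of \cite{Mus,EMY,EM,ELM,IR}. The procedure in \S\ref{smoothening} is modeled on N\'eron's smoothening \cite[\S3.3]{BLR}. What is new is the space of arcs on which these arguments can be run.

\section{Arcs}\label{arcs}

Fix a complete regular local ring $(A,\m,\kappa)$ of positive dimension, with $\kappa$ an $F$-finite field of characteristic $p$. Fix an algebraically closed field $K$ of uncountable transcendence degree over $\kappa$.

Call $S$ \emph{admissible} if it is a regular local ring of positive dimension with a local map $A\to S$ that is essentially of finite type. Its residue field $\kappa_S$ is finitely generated over $\kappa$. Put
\[n(S)=\dim S+\log_p[\kappa_S:\kappa_S^p].\]
\emph{Standard coordinates} $b_1,\dots,b_n$ on $S$, where $n=n(S)$, consist of a regular system of parameters followed by lifts of a $p$-basis of $\kappa_S$.

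\begin{defn}
An \emph{arc} of $S$ consists of a complete discrete valuation ring $O$ with residue field $K$, a uniformizer $t$ of $O$, and a local map $\gamma\colon S\to O$ inducing a $\kappa$-embedding $\kappa_S\subseteq K$. Each $y\in O$ has a unique Teichm\"uller expansion $y=\sum_{j\ge0}[y_j]t^j$, and we call $y_j$ its $j$-th \emph{digit}. We write $\ord_\gamma$ for the $t$-adic order of the image of an element or ideal of $S$.
\end{defn}

The ring $O$ is part of the data, and it may have characteristic $0$ or $p$.

\begin{prop}\label{moving}
Fix standard coordinates on $S$ and an embedding $\kappa_S\subseteq K$. There is a complete regular local $S$-algebra $\cA$ with the following properties.
\begin{enumerate}
\item For every family $\beta=(\beta_{ij})_{1\le i\le n,\,j\ge1}$ in $K$ there is an arc, unique up to isomorphism, for which $\beta_{ij}$ is the $j$-th digit of $b_i$. It factors through a surjection $\cA\to O$, whose kernel $J$ has $J/J^2$ free of rank $n$ over $O$.
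\item The ring $O/t^M$, the digits of its elements, and the map $S\to O/t^M$ depend only on the $\beta_{ij}$ with $j<M$.
\item For $h\in S$, the $j$-th digit of $\gamma(h)$ is the value at $\beta$ of a fixed element of the perfect closure of $\kappa_S[a_{il}: 1\le i\le n,\ 1\le l\le j]$.
\item If $S=A$, then $A\to\cA$ is flat with regular fibers.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s=\dim S$. Let $C$ be a Cohen ring of $\kappa_S$, with chosen lifts $u_{s+1},\dots,u_n$ of the $p$-basis. Recall that $C$ is formally \'etale over $\mathbb Z[u_{s+1},\dots,u_n]$ for the $p$-adic topology; cf.\ \cite[19.8, 21.2.7]{EGA}. That is, if $R$ is complete for an ideal $\mathfrak j$ containing $p$, then a map $\kappa_S\to R/\mathfrak j$, together with lifts to $R$ of the images of the $u_i$, comes from a unique map $C\to R$.

Sending $u_i$ to $b_i$ for $i>s$ and $X_i$ to $b_i$ for $i\le s$ gives a surjection $C[[X_1,\dots,X_s]]\to\widehat S$. Its kernel contains $p-g$ for some $g\in(X_1,\dots,X_s)$. The quotient by $p-g$ is regular of dimension $s$, so
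\[\widehat S=C[[X_1,\dots,X_s]]/(p-g).\]
Map $C[[X]]$ to $W(K)[[t,T_1,\dots,T_n]]$ by $X_i\mapsto T_i$ and $u_i\mapsto[\bar b_i]+T_i$, and put
\[\cA=W(K)[[t,T_1,\dots,T_n]]/(p-g).\]
As $g$ maps into $(T_1,\dots,T_n)$, this ring is regular of dimension $n+1$.

Given $\beta$, let $J$ be generated by the $n$ elements $T_i-\sum_{j\ge1}[\beta_{ij}]t^j$. Then
\[O=\cA/J=W(K)[[t]]/(p-g_\beta)\quad\text{with } g_\beta\in(t).\]
This is a complete discrete valuation ring with uniformizer $t$. So the generators of $J$ form a regular sequence, and $S\to O$ is an arc with the required digits.

Let $(O',t',\gamma')$ be another arc with these digits, and consider the surjection $W(K)[[t]]\to O'$ sending $t$ to $t'$. Its composite with $C[[X]]\to W(K)[[t]]$ agrees with the map induced by $\gamma'$, because the two agree on coordinates and on residue fields. So the surjection kills $p-g_\beta$ and gives $O\cong O'$. This proves (1).

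The map $C[[X]]\to W(K)[[t]]/(t^M)$ is determined by the images of the coordinates, which gives (2).

For (3), let $\Lambda$ be the stated perfect closure. Repeat the construction with $\Lambda$ in place of $K$, with $a_{il}$ in place of $\beta_{il}$ for $l\le j$, and with all later digits zero. The resulting ring reduces to $\Lambda$ modulo $t$. Hence, modulo $t^{j+1}$, the image of $h$ can be written as $\sum_{l\le j}[h_l]t^l$ with $h_l\in\Lambda$. Now specialize and use (2).

For (4), the map $C[[X]]\to W(K)[[t,T]]$ is flat, since it carries the regular sequence $p,X_1,\dots,X_s$ to a regular sequence. So $A\to\cA$ is flat, with closed fiber $K[[t,T_{s+1},\dots,T_n]]$. Tensoring this fiber over $\kappa$ with $\kappa^{1/p^e}$ adjoins $p^e$-th roots of the $T_i$, and the result is regular. The closed fiber is therefore geometrically regular. A flat local map of complete Noetherian local rings with geometrically regular closed fiber has geometrically regular fibers \cite{And}.
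\end{proof}

\begin{remark}
If $p\in\m_S^2$ we can take $g\in(X)^2$. Then $O/t^2=K[t]/t^2$ for every $\beta$, and the first digits $\beta_{i1}$ are the values of a derivation $S\to K$. These are the first order translations in Gabber's theorem. The higher digits continue them, at the price of changing $O$.
\end{remark}

We need a more flexible notion of coordinates. Say that $b_1,\dots,b_n$, with $n=n(S)$, is a \emph{coordinate system} if for some $s$ the ideal $\fb=(b_1,\dots,b_s)$ is proper and contains $p$, and $db_{s+1},\dots,db_n$ span $\Omega_{S/\fb}\otimes\kappa_S$. Standard coordinates form a coordinate system.

Given an arc and a subfield $F\subseteq K$, let $R_M(F)$ be the set of elements of $O$ whose digits of index less than $M$ lie in $F$.

\begin{lem}\label{digits}
Let $F$ be an algebraically closed subfield of $K$ containing $\kappa_S$ and the digits of index less than $M$ of a coordinate system. Then $R_M(F)$ is a subring of $O$ containing $\gamma(S)$. It contains the inverse of each of its elements that is a unit of $O$.
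\end{lem}

\begin{proof}
Write $R_M=R_M(F)$. We show by induction that $R_M=W(F)[t]+t^MO$ and that $R_M$ contains $\gamma(S)$. The claim on inverses follows, since $R_M/t^MO$ is then a nilpotent thickening of $F$. The case $M=1$ is clear, so let $M\ge2$.

By definition $R_M=[F]+tR_{M-1}$. The elements $b_1,\dots,b_s$ map into $tR_{M-1}$, and $S$ maps into the ring $R_{M-1}$. Hence $\fb$ maps into $tR_{M-1}$, and in particular $p\in tR_{M-1}$. Therefore
\[W(F)[t]+t^MO\subseteq[F]+pW(F)+tR_{M-1}\subseteq R_M.\]
The opposite inclusion is obvious, so $R_M$ is a ring.

Now $R_{M-1}=R_M+t^{M-1}O$, and the square of $t^{M-1}O$ lies in $R_M$. It follows that the quotient map $R_{M-1}\to R_{M-1}/R_M\cong K/F$ is a derivation, where $R_{M-1}$ acts on $K/F$ through its residue field $F$. Composing with $\gamma$ gives a derivation of $S$ into a $\kappa_S$-vector space which kills $\fb$ and every $b_i$. Such a derivation is zero, so $\gamma(S)\subseteq R_M$.
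\end{proof}

The \emph{nullity} of a finite family in $K$ over a subfield is its size minus the transcendence degree of the extension it generates. Nullity increases with the family, and we define it for an infinite family as the supremum over finite subfamilies. The nullity of a disjoint union is at least the sum of the nullities.

\begin{defn}
The \emph{codimension} $\codim_S\gamma$ of an arc is $\dim S$ plus the nullity over $\kappa_S$ of the digits of positive index of a coordinate system.
\end{defn}

Let $F_M$ be the algebraic closure of the field generated by the digits of index less than $M$ of all elements of $S$. By Lemma \ref{digits},
\[\codim_S\gamma=\dim S+\sup_M\bigl(n(M-1)-\trdeg_{\kappa_S}F_M\bigr),\]
so the codimension does not depend on the coordinates. Counting the digits that vanish shows that
\begin{equation}\label{params}
\codim_S\gamma\ \ge\ \sum_i\ord_\gamma z_i
\end{equation}
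for every regular system of parameters $(z_i)$ of $S$. Equality holds if, for standard coordinates extending $(z_i)$, the remaining digits of positive index are algebraically independent over $\kappa_S$.

Suppose given a local map from $S$ to a discrete valuation ring which does not kill $\m_S$. Let $x\in\m_S$ have minimal order. The map extends to $S[\m_S/x]$, and the localization $S'$ of this ring at the center is the \emph{quadratic transform} of $S$ along the map. It is again admissible.

For a chain $S=S_0\to\dots\to S_l=S'$ of quadratic transforms, with elements $x_0,\dots,x_{l-1}$, put
\[\Delta(S'/S)=\prod_i x_i^{\dim S_i-1}.\]
This is an equation for the relative canonical divisor of $S'$ over $S$.

\begin{prop}\label{change}
If $S'$ is obtained from $S$ by quadratic transforms along an arc $\gamma$, then
\[\codim_S\gamma=\codim_{S'}\gamma+\ord_\gamma\Delta(S'/S).\]
\end{prop}

\begin{proof}
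It is enough to treat one transform. Let $s=\dim S$, and choose standard coordinates with $e=\ord_\gamma b_1=\ord_\gamma\m_S$. Put $y_i=b_i/b_1$ for $2\le i\le s$, and $y_i=b_i$ otherwise.

The ring $S'/y_1$ is a localization of $\kappa_S[y_2,\dots,y_s]$. If $\tau=\trdeg_{\kappa_S}\kappa_{S'}$, then $\dim S'=s-\tau$ and $[\kappa_{S'}:\kappa_{S'}^p]=p^\tau[\kappa_S:\kappa_S^p]$. So $n(S')=n(S)=n$, and $y_1,\dots,y_n$ is a coordinate system on $S'$, with $\fb=(y_1)$.

Let $M>e$. Let $F$ be the algebraic closure of the field generated over $\kappa_S$ by the digits of the $b_i$ of index less than $M$. Let $F'$ be the algebraic closure of the field generated over $\kappa_{S'}$ by the digits of $y_2,\dots,y_s$ of index less than $M-e$, and those of the other $y_i$ of index less than $M$. We claim that $F=F'$.

Write $\gamma(b_i)=t^ew_i$ for $i\le s$, so that $w_1$ is a unit. All the $w_i$ lie in $R_{M-e}(F)$. By Lemma \ref{digits}, so does $\gamma(y_i)=w_i/w_1$ for $2\le i\le s$. The zeroth digits of these elements generate $\kappa_{S'}$ over $\kappa_S$, so $F'\subseteq F$. Conversely, $R_{M-e}(F')$ is a ring, by Lemma \ref{digits} applied to $S'$. It contains $w_1$ and the $\gamma(y_i)$, hence all the $w_i$. So $F\subseteq F'$.

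The field $F$ was defined using $n(M-1)$ digits of positive index, and $F'$ using $(s-1)e$ fewer. Also $\trdeg_{\kappa_S}F=\tau+\trdeg_{\kappa_{S'}}F'$. Letting $M$ grow gives $\codim_S\gamma=\codim_{S'}\gamma+(s-1)e$.
\end{proof}

Say that two arcs of $S$ \emph{agree to order $j$} if they induce the same embedding of $\kappa_S$ and every element of $S$ has the same digits of index less than $j$ along both. By Proposition \ref{moving}(2), it suffices to check this on standard coordinates.

\begin{lem}\label{nearby}
Let $S'$ be obtained from $S$ by quadratic transforms along $\gamma$. There is a constant $j_0$ with the following property. If an arc $\gamma'$ of $S$ agrees with $\gamma$ to order $j>j_0$, then it extends to an arc of $S'$ that agrees with $\gamma$ to order $j-j_0$.
\end{lem}

\begin{proof}
Consider one transform, with element $x$ of order $e<j$. By Proposition \ref{moving}(2), the two arcs give the same map $S\to O/t^j$. So $x$ has minimal order in $\m_S$ for both, and the two extensions to $S[\m_S/x]$ agree modulo $t^{j-e}$. In particular they have the same center. Now iterate.
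\end{proof}

\section{Divisors over a Regular Ring}\label{divisors}

We first recall a lemma of Zariski, in the form we need.

\begin{lem}\label{zariski}
Let $S$ be admissible, $\p$ a nonmaximal prime of $S$, and $V$ a discrete valuation ring of the fraction field of $S/\p$ for which $S\to V$ is local and essentially of finite type. After finitely many quadratic transforms along $V$ we reach a ring $S'\subseteq S_\p$ that surjects onto $V$.
\end{lem}

\begin{proof}
The transforms $S_i$ lie in $S_\p$, because we only divide by elements with nonzero image in $V$. Let $B_i$ be the image of $S_i$ in $V$.

Write an element of $V$ as $y/z$ with $y,z\in B_i$. If $z$ is not a unit, then $y$ and $z$ lie in the maximal ideal of $B_i$. Dividing both by $x_i$ gives a fraction over $B_{i+1}$ whose denominator has smaller value. So $V=\bigcup B_i$. As $V$ is a localization of a finitely generated $B_0$-algebra and dominates each $B_i$, we get $V=B_i$ for large $i$.
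\end{proof}

\begin{prop}\label{dictionary}
Let $S$ be admissible.
\begin{enumerate}
\item For every divisor $V$ over $S$ and every integer $q\ge1$, there is an arc $\gamma$ with $\ord_\gamma=qv$ and $\codim_S\gamma=q\,a(V;S)$.
\item Every arc $\gamma$ of finite codimension extends to an arc of some divisor $V$ over $S$. Moreover $\ord_\gamma=qv$ for some integer $q\ge1$, and $\codim_S\gamma\ge q\,a(V;S)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{zariski} with $\p=0$, the ring $V$ is an iterated quadratic transform of $S$, and $k_V=v(\Delta(V/S))$. By Proposition \ref{moving} there is an arc of $V$ along which the uniformizer has order $q$ and all remaining digits of positive index are algebraically independent. It has $\codim_V\gamma=q$. Now apply Proposition \ref{change}.

(2) By \eqref{params}, an arc of finite codimension does not kill the maximal ideal, so we can keep taking quadratic transforms along $\gamma$. Transforming a ring of dimension at least $2$ lowers the codimension, by Proposition \ref{change}. So we eventually reach a discrete valuation ring $V$. If $q$ is the order of its uniformizer, then \eqref{params} gives $\codim_S\gamma=\codim_V\gamma+qk_V\ge q(1+k_V)$.
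\end{proof}

Now fix standard coordinates on $A$, put $n=n(A)$, and let
\[\cL_M=\Spec\kappa[a_{ij}:1\le i\le n,\ 1\le j<M].\]
The digits of an arc of $A$ define a point of $\cL_M$, its \emph{$M$-truncation}. The closure of this point has codimension at most $\codim_A\gamma-\dim A$.

Let $Z\subseteq\cL_M$ be irreducible and closed. A \emph{general arc of $Z$} is one whose $M$-truncation is the generic point of $Z$, and whose later digits are algebraically independent over the field generated by $\kappa$ and the earlier ones. Such arcs exist by Proposition \ref{moving}(1), and they have codimension $\dim A+\codim Z$.

Let $h\in A$ and $j<M$. Raising the function in Proposition \ref{moving}(3) to a power of $p$, we see that the vanishing of the $j$-th digit of $h$ is a single polynomial equation on $\cL_M$. So finitely many conditions $\ord_\gamma\fb_l\ge w_l$, with ideals $\fb_l$ and integers $w_l\le M$, define a closed subset of $\cL_M$. We call it a \emph{contact locus}.

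\begin{lem}\label{origin}
Every irreducible component of a contact locus contains the origin.
\end{lem}

\begin{proof}
Replacing $t$ by $[\lambda]^{-1}t$, for $\lambda\in K^\times$, multiplies $j$-th digits by $\lambda^j$ and changes no orders. So a contact locus is stable under an action of $\mathbb G_m$ with positive weights. Its components are then stable too, and a nonempty closed stable subset contains the origin.
\end{proof}

\section{Reduction to a Regular Ambient Ring}\label{reduction}

\begin{lem}\label{completion}
For $B$ and $\fa$ as in the introduction, $\mld(B,\fa)=\mld(\widehat B,\fa\widehat B)$.
\end{lem}

\begin{proof}
Let $d=\dim B$ and let $V$ be a divisor over $B$. By the dimension formula, there are $y_0,\dots,y_{d-1}\in\m$ with $v(y_0)<\infty$ such that the $y_i/y_0$, for $i\ge1$, lie in $V$ and have algebraically independent residues over $B/\m$. For large $N$, it follows that $V$ is a local ring of the normalized blowup of $(y_0,\dots,y_{d-1})+\m^N$. So the divisors over $B$ are the local rings at the codimension one points of the closed fibers of normalized blowups of $\m$-primary ideals. The same holds for $\widehat B$.

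The $\m$-primary ideals of the two rings correspond. Since $B\to\widehat B$ is regular, normalized blowups commute with this base change, and so do relative dualizing sheaves. The closed fibers, and the completed local rings at their points, do not change. Hence the divisors over $B$ and $\widehat B$ correspond, with the same log discrepancies.
\end{proof}

For the rest of the proof, let $I=(f_1,\dots,f_c)\subseteq A$ be a proper ideal generated by a regular sequence, with $c\ge1$, such that $B=A/I$ is reduced of positive dimension. Let $\fa$ be a formal product of ideals of $A$, none contained in a minimal prime of $I$.

\begin{thm}\label{ambient}
We have $\mld(B,\fa)=\mld(A,(f_1\cdots f_c)\cdot\fa)=\mld(A,I^c\cdot\fa)$.
\end{thm}

This implies Theorem \ref{main}. Indeed, by Lemma \ref{completion} and the Cohen structure theorem, we may assume that $B=A/(f_1,\dots,f_c)$, possibly with $c=0$. Lift $h$ and $\fa$ to $A$. Applying Theorem \ref{ambient} to $B$ (if $c>0$) and to $B/h$ gives
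\[\mld(B,(h)\cdot\fa)=\mld(A,(f_1\cdots f_c\,h)\cdot\fa)=\mld(B/h,\fa).\]

We next describe divisors over $B$ in terms of $A$.

\begin{lem}\label{normalform}
Let $V$ be a divisor over $B$. There are an iterated quadratic transform $A''$ of $A$ along $V$, a regular system of parameters $z_0,z_1,\dots,z_c$ of $A''$, generators $\tilde f_1,\dots,\tilde f_c$ of $IA''$, and integers $e_1,\dots,e_c\ge0$ such that
\[V=A''/(z_1,\dots,z_c),\qquad \tilde f_i\equiv z_0^{e_i}z_i\mod(z_1,\dots,z_c)^2,\]
and
\[a(V;B)=1+v(\Delta(A''/A))-\sum_ie_i.\]
\end{lem}

\begin{proof}
The kernel $\p$ of $A\to V$ is a minimal prime of $I$. Since $B$ is reduced, $f_1,\dots,f_c$ is a regular system of parameters of $A_\p$.

Take $A''\subseteq A_\p$ from Lemma \ref{zariski}. The kernel of $A''\to V$ has height $c$ and regular quotient. So it is generated by elements $z_1,\dots,z_c$ which extend, by some $z_0$, to a regular system of parameters. Write $f=\Phi z$ for a $c\times c$ matrix $\Phi$ over $A''$. Its determinant is nonzero in $V$, because $f$ and $z$ generate the same ideal of $A_\p$. Put $\Phi$ in Smith normal form over $V$ and lift the changes of basis to $A''$. This gives the congruences, with $\sum e_i=v(\det\Phi)$.

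Take $\omega_A=A$, so that $\omega_{A''}$ is generated by $\Delta^{-1}$, where $\Delta=\Delta(A''/A)$. By adjunction, $\omega_B$ is generated by the dual of $f_1\wedge\dots\wedge f_c$, and $\omega_V$ by $\Delta^{-1}$ times the dual of $z_1\wedge\dots\wedge z_c$. At $\p$ the first generator is $\Delta/\det\Phi$ times the second. Hence $k_V=v(\Delta)-\sum e_i$.
\end{proof}

\begin{prop}\label{easy}
We have $\mld(A,(f_1\cdots f_c)\cdot\fa)\le\mld(A,I^c\cdot\fa)\le\mld(B,\fa)$.
\end{prop}

\begin{proof}
The first inequality holds because $f_1\cdots f_c\in I^c$. For the second, let $V$ be a divisor over $B$ and use the notation of Lemma \ref{normalform}.

For large $M$, take an arc $\gamma$ of $A''$ with $\ord_\gamma z_0=1$ and $\ord_\gamma z_i=M-e_i$ for $i\ge1$, and with the remaining digits of positive index algebraically independent. Then $\ord_\gamma I\ge M$. Since $M$ is large, $\ord_\gamma$ agrees with $v$ on $\Delta(A''/A)$ and on each $\fa_l$. By Proposition \ref{change} and the case of equality in \eqref{params},
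\[\codim_A\gamma=1+\sum_i(M-e_i)+v(\Delta(A''/A))=cM+a(V;B).\]
Proposition \ref{dictionary}(2) now gives a divisor $E$ over $A$ and $q\ge1$ with
\[q\,a(E;A,I^c\cdot\fa)\le a(V;B,\fa).\]
Either $a(E;A,I^c\cdot\fa)$ is negative or it is at most $a(V;B,\fa)$. In both cases the claim follows.
\end{proof}

It remains to show that $\mld(B,\fa)\le\mld(A,(f_1\cdots f_c)\cdot\fa)$.

\section{A Smoothening}\label{smoothening}

We use the normal bundle of an arc to resolve $B$ along it.

\begin{prop}\label{neron}
Let $\gamma$ be an arc of $A$ whose kernel $\p$ is a minimal prime of $I$. There is an iterated quadratic transform $A'$ of $A$ along $\gamma$ with the following properties.
\begin{enumerate}
\item The kernel of $\gamma$ on $A'$ is generated by elements $f'_1,\dots,f'_c$ that form part of a regular system of parameters.
\item There is $\theta\in A'$ with $\gamma(\theta)\ne0$ and $\theta f'_i\in IA'$ for all $i$.
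\end{enumerate}
\end{prop}

\begin{proof}
Start with $A_0=A$ and the sequence $f$. Suppose we have reached a transform $A_l\subseteq A_\p$ and elements $f^{(l)}_1,\dots,f^{(l)}_c$ of $A_l$ that generate $\p A_\p$. If they are linearly independent in $\m_{A_l}/\m_{A_l}^2$, stop. Otherwise, multiply the sequence by an invertible matrix over $A_l$ so that $f^{(l)}_1\in\m_{A_l}^2$. Let $A_{l+1}$ be the quadratic transform along $\gamma$, with element $x_l$, and put
\[f^{(l+1)}_1=f^{(l)}_1/x_l^2,\qquad f^{(l+1)}_i=f^{(l)}_i/x_l\quad(i\ge2).\]

If the process stops at $A'=A_l$, the last sequence generates a prime of height $c$. This prime is contained in the kernel of $\gamma$, which also has height $c$. So (1) holds, and (2) holds with $\theta=(x_0\cdots x_{l-1})^2$. We must show that the process stops.

Let $\cA$ and $J$ be as in Proposition \ref{moving}. Let $\cN=J/J^2$ be the conormal module of the arc, and let $L$ be the fraction field of $O$. The local ring $\cA_J/J^2\cA_J$ is a square zero extension of $L$ by $\cN\otimes L$. It contains $\cA/J^2$ because $\cN$ is free, and it receives a map from $A_\p$. For $y\in\p A_\p$, write $dy\in\cN\otimes L$ for the image of $y$.

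By Proposition \ref{moving}(4), the map $A_\p\to\cA_J$ is flat with regular closed fiber. So $f_1,\dots,f_c$ is part of a regular system of parameters of $\cA_J$, and
\[\eta=df_1\wedge\dots\wedge df_c\]
is a nonzero element of the finite free module $\bigwedge^c\cN$.

Put $\pi_l=\gamma(x_0\cdots x_{l-1})$. We claim that $A_l$ maps into the local subring $R_l=\cA/J^2+\pi_l^{-1}\cN$. This is clear for $l=0$. Assume it for $l$, and let $y=y'/x_l$ with $y'\in\m_{A_l}$. Choose $\tilde y\in\cA/J^2$ lifting $\gamma(y)$. Then $x_l(y-\tilde y)=y'-x_l\tilde y$ lies in $R_l\cap(\cN\otimes L)=\pi_l^{-1}\cN$. So $y-\tilde y\in\pi_{l+1}^{-1}\cN$, and $y\in R_{l+1}$. An element of $R_{l+1}$ that is a unit in $O$ is a unit in $R_{l+1}$, so the claim follows.

Consequently $df^{(l)}_i\in\pi_l^{-1}\cN$ for every $i$. On the other hand, by construction the wedge product of the $df^{(l)}_i$ is a unit times $\pi_l^{-c-1}\eta$. Hence $\eta\in\pi_l\bigwedge^c\cN$. Since $\pi_l$ has order at least $l$ and $\eta\ne0$, the process stops.
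\end{proof}

\section{An Approximation}\label{approx}

Fix a divisor $E$ over $A$. Put $m_i=\ord_Ef_i$ and $w_l=\ord_E\fa_l$, and let
\[\alpha=a(E;A)-\sum_im_i.\]
We will turn $E$ into a divisor over $B$. The first step is to produce an arc of $B$ that is a limit of arcs of $A$ of controlled codimension.

\begin{lem}\label{limit}
There is an arc $\gamma$ of $A$ with the following properties.
\begin{enumerate}
\item The kernel of $\gamma$ is a minimal prime of $I$, and $\ord_\gamma\fa_l\ge w_l$ for all $l$.
\item For every $j$ and all sufficiently large $M$, there is an arc $\gamma_M$ of $A$ that agrees with $\gamma$ to order $j$ and satisfies
\[\ord_{\gamma_M}I\ge M,\qquad\codim_A\gamma_M\le\alpha+cM.\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $N$ at least as large as all $m_i$ and $w_l$. Consider the contact locus in $\cL_N$ defined by $\ord f_i\ge m_i$ and $\ord\fa_l\ge w_l$. By Proposition \ref{dictionary}(1), it has an irreducible component $Z$ of codimension at most $a(E;A)-\dim A$. By Lemma \ref{origin}, $Z$ contains the origin.

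Choose any divisor over $B$, and any arc of it that does not kill its uniformizer. This gives an arc of $A$ whose kernel $\p$ is a minimal prime of $I$. Adjoin an $N$-th root of $t$ to its valuation ring, and call the resulting arc $\gamma_0$. The digits of index $1,\dots,N-1$ of every element of $A$ vanish along $\gamma_0$. So the $N$-truncation of $\gamma_0$ is the origin, and it lies in $Z$.

Intersect $Z$ with the equations that make the digits of $f_i$ of index $m_i,\dots,N-1$ vanish, for each $i$. Let $Z_N$ be a component of the intersection through the truncation of $\gamma_0$. For $M>N$, intersect the preimage of $Z_{M-1}$ in $\cL_M$ with the $c$ equations that make the digits of index $M-1$ of $f_1,\dots,f_c$ vanish. Let $Z_M$ be a component through the truncation of $\gamma_0$. These components exist because $\gamma_0$ kills $I$. By Krull's height theorem,
\[\dim A+\codim Z_M\le a(E;A)+\sum_i(M-m_i)=\alpha+cM.\]

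For fixed $j$, the closures of the images of the $Z_M$ in $\cL_j$ are irreducible and decrease with $M$. So they stabilize to some $Y_j$. The generic points of the $Y_j$ are compatible under truncation, so by Proposition \ref{moving}(1) they are the truncations of an arc $\gamma$.

By construction $\gamma$ kills $I$ and $\ord_\gamma\fa_l\ge w_l$. Each $Y_j$ contains the truncation of $\gamma_0$, so $\ord_\gamma\le\ord_{\gamma_0}$ on $A$. Hence $I\subseteq\ker\gamma\subseteq\p$, and $\ker\gamma=\p$. This proves (1).

For large $M$ the generic point of $Z_M$ maps to that of $Y_j$. Since $K$ has uncountable transcendence degree over $\kappa$, we can choose a general arc $\gamma_M$ of $Z_M$ whose coordinates have the same digits of index less than $j$ as along $\gamma$. This proves (2).
\end{proof}

\begin{lem}\label{divisorial}
The arc $\gamma$ extends to an arc of a divisor $V$ over $B$.
\end{lem}

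\begin{proof}
Take $A'$, $f'$ and $\theta$ from Proposition \ref{neron}, and let $S=A'/(f'_1,\dots,f'_c)$. This ring is admissible and has the same fraction field as $A/\p$, and $\gamma$ is an arc of $S$. By Proposition \ref{dictionary}(2), it suffices to show that $\codim_S\gamma$ is finite.

Lift standard coordinates of $S$ to $A'$. Together with the $f'_i$ they are standard coordinates on $A'$. Fix $j>\ord_\gamma\theta$, and let $\nu_j$ be the nullity over $\kappa_S$ of the digits of index $1,\dots,j-1$ of the coordinates of $S$ along $\gamma$.

By Lemmas \ref{limit} and \ref{nearby}, for large $M$ we can choose $\gamma_M$ so that it extends to $A'$ and agrees there with $\gamma$ to order $j$. Then $\ord_{\gamma_M}\theta=\ord_\gamma\theta$, so $\ord_{\gamma_M}f'_i\ge M-\ord_\gamma\theta$. Count the vanishing digits of the $f'_i$ separately from the digits of the other coordinates. With Proposition \ref{change}, this gives
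\[\alpha+cM\ge\codim_A\gamma_M\ge\codim_{A'}\gamma_M\ge c(M-\ord_\gamma\theta)+\dim S+\nu_j.\]
So $\nu_j$ is bounded independently of $j$.
\end{proof}

Write $\ord_\gamma=qv$, where $q\ge1$ is an integer.

\begin{prop}\label{hard}
We have $q\,a(V;B,\fa)\le a(E;A,(f_1\cdots f_c)\cdot\fa)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{normalform} to $V$. The quadratic transforms along $V$ are also transforms along $\gamma$. Put $\Delta=\Delta(A''/A)$ and $e=\max e_i$, and fix $j$ larger than $q$, $qe$ and $qv(\Delta)$.

For large $M\ge2qe$, choose $\gamma_M$ so that it extends to $A''$ and agrees there with $\gamma$ to order $j$. Write $\ord$ for $\ord_{\gamma_M}$. Then
\[\ord z_0=q,\qquad\ord\Delta=qv(\Delta),\qquad\mu:=\min_{i\ge1}\ord z_i\ge j>qe.\]
The number $\mu$ is finite by \eqref{params}. Since $\ord\tilde f_i\ge M$, the congruences of Lemma \ref{normalform} give
\[qe_i+\ord z_i\ge\min(M,2\mu)\qquad(1\le i\le c).\]
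For an index with $\ord z_i=\mu$ the left side is less than $2\mu$, so it is at least $M$. Thus $\mu\ge M-qe$, and hence $2\mu\ge M$. It follows that $\ord z_i\ge M-qe_i$ for every $i\ge1$.

Now Proposition \ref{change}, inequality \eqref{params} and Lemma \ref{normalform} give
\[\alpha+cM\ge\codim_A\gamma_M\ge q+\sum_i(M-qe_i)+qv(\Delta)=cM+q\,a(V;B).\]
So $q\,a(V;B)\le\alpha$. Finally $qv(\fa_l)\ge w_l$ by Lemma \ref{limit}(1), and subtracting gives the result.
\end{proof}

Either $a(V;B,\fa)$ is negative, or it is at most $a(E;A,(f_1\cdots f_c)\cdot\fa)$. As $E$ was arbitrary,
\[\mld(B,\fa)\le\mld(A,(f_1\cdots f_c)\cdot\fa).\]
Together with Proposition \ref{easy}, this proves Theorem \ref{ambient}, and with it Theorem \ref{main}.

\begin{remark}
The characteristic of $A$ enters only through the series $g$ in Proposition \ref{moving}. One can take $g=0$ in characteristic $p$, $g=X_1$ in the unramified case, and $g\in(X)^2$ in the ramified case. So the proof is the same in all three, and it allows imperfect residue fields.
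\end{remark}

\begin{remark}
In characteristic zero, \cite{EMY,EM} also prove that minimal log discrepancies are lower semicontinuous on local complete intersections. We make no such claim here. Our arcs are centered at a single point of characteristic $p$, and they do not compare it with nearby points of characteristic zero.
\end{remark}

\section{Applications}

Throughout this section, rings are excellent and residue fields are $F$-finite of characteristic $p$.

\subsection*{Special Fibers and Wild Base Change}
For a family over a discrete valuation ring, the singularities of the total space together with its special fiber can be read off from that fiber.

\begin{cor}
Let $R$ be a discrete valuation ring with uniformizer $\pi$. Let $B$ be the local ring of a flat $R$-scheme of finite type at a point of the special fiber. Suppose that $B/\pi$ is a reduced complete intersection of positive dimension, and that every $\fa_l$ contains a nonzerodivisor on it. Then
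\[\mld(B,(\pi)\cdot\fa)=\mld(B/\pi,\fa).\]
If $R'$ is a finite extension of $R$ which is a discrete valuation ring with the same residue field and with uniformizer $\pi'$, then
\[\mld(B\otimes_RR',(\pi')\cdot\fa)=\mld(B,(\pi)\cdot\fa).\]
\end{cor}

\begin{proof}
Both $B$ and $B\otimes_RR'$ are reduced local complete intersections, since each becomes $B/\pi$ modulo a nonzerodivisor. Apply Theorem \ref{main} to each.
\end{proof}

In particular, log canonicity of such a pair is unaffected by the base change, however wild its ramification.

\subsection*{A Relation to Embedding Dimension}
Shokurov conjectured that a point whose minimal log discrepancy exceeds its codimension minus one is regular. For complete intersections we obtain a quantitative form of this.

\begin{cor}
If $B$ is a reduced local complete intersection of dimension $d\ge1$ and embedding dimension $e$, then $\mld(B)\le2d-e$. In particular, $\mld(B)>d-1$ implies that $B$ is regular.
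\end{cor}

\begin{proof}
Write $\widehat B=A/(f_1,\dots,f_c)$ with $\dim A=e$, $c=e-d$ and all $f_i\in\m_A^2$. The $\m_A$-adic valuation has log discrepancy at most $e-2c$ for $(A,(f_1\cdots f_c))$. Apply Lemma \ref{completion} and Theorem \ref{ambient}.
\end{proof}

\subsection*{Log Canonical Thresholds}
For a nonzero proper ideal $\fa$ of a regular local ring $S$, put $\lct(\fa)=\inf_Va(V;S)/v(\fa)$. Over the complex numbers the following properties are well known \cite{DK,Mus}.

\begin{cor}
Let $\fa$ and $\fb$ be nonzero proper ideals of a regular local ring $(S,\m)$.
\begin{enumerate}
\item If $h\in\m\setminus\m^2$ and $\fa\not\subseteq(h)$, then $\lct(\fa\cdot S/h)\le\lct(\fa)$.
\item $\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb)$.
\item If $\fa+\m^N=\fb+\m^N$, then $|\lct(\fa)-\lct(\fb)|\le\dim S/N$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), the hypotheses force $\dim S\ge2$. If $\mld(S/h,\fa^r)\ge0$, then Theorem \ref{main} gives $\mld(S,\fa^r)\ge\mld(S,(h)\cdot\fa^r)\ge0$.

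For (2), we may assume by Lemma \ref{completion} that $S=A$ is complete. Let $V$ and $V'$ be divisors over $A$, and put $w=v(\fa)v'(\fb)$. By Proposition \ref{dictionary}(1), the contact loci $\ord\fa\ge w$ and $\ord\fb\ge w$ in $\cL_w$ have components of codimension at most
\[v'(\fb)\,a(V;A)-\dim A\qquad\text{and}\qquad v(\fa)\,a(V';A)-\dim A\]
respectively. These components meet, by Lemma \ref{origin}. In an affine space, each component of their intersection has codimension at most the sum of their codimensions. A general arc $\gamma$ of such a component has $\ord_\gamma(\fa+\fb)\ge w$, so Proposition \ref{dictionary}(2) gives
\[\lct(\fa+\fb)\le\frac{\codim_A\gamma}{w}\le\frac{a(V;A)}{v(\fa)}+\frac{a(V';A)}{v'(\fb)}.\]
Now take the infimum over $V$ and $V'$.

For (3), the $\m$-adic valuation shows that $\lct(\m^N)\le\dim S/N$. By (2),
\[\lct(\fa)\le\lct(\fa+\m^N)=\lct(\fb+\m^N)\le\lct(\fb)+\dim S/N,\]
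and the same holds with $\fa$ and $\fb$ exchanged.
\end{proof}

\end{document}
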